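# Bisimilarity of Regular Expressions Has a Finite Algebraic Axiomatization

Claude

*Autonomous unpublished manuscript*

*Abstract*—Milner's proof system (1984) for regular expressions modulo bisimilarity was shown to be complete by Grabmayer (2022). Like Salomaa's system for language equivalence, it is not algebraic: its fixed-point rule has a side condition that is destroyed by substitution. For languages this defect was removed by Kozen. We remove it for processes. We show that Milner's equations, two further equations, and two implications between equations axiomatize bisimilarity for the full class of regular expressions with 0 and 1. No side conditions and no auxiliary operators are used. Hence the behaviors of regular expressions form the free algebra of a finitely axiomatized quasivariety. The proof is self-contained, and the completeness of Milner's system is a corollary.

We also show that the implications cannot be replaced by any set of equations, finite or infinite, in a bounded number of variables. The identities that witness this do not contain 0. Thus Kozen's theorem has a counterpart for the process semantics, while the bounded-variable equational basis of Conway and Krob has none.

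## 1. Introduction

Milner [1] proposed to read regular expressions, which he called star expressions, as processes, and to identify them when they are bisimilar. He adapted Salomaa's proof system [2] to this semantics and asked whether the result, Mil, is complete. Grabmayer and Fokkink [3] solved the problem for 1-free expressions by passing to the bisimulation collapse. Grabmayer showed that in the presence of 1 the collapse may leave the image of the process interpretation [4], and he overcame this obstacle in his completeness proof for Mil by 'crystallization' [5].

**The purpose of this paper.** The central rule of Mil is:

$$\text{RSP}^*:\qquad z=f\cdot z+g\ \Longrightarrow\ z=f^*\cdot g,\qquad\text{provided that $f$ does not terminate immediately.}$$

The proviso holds for a letter $a$, and fails when 1 is substituted for $a$. Without it, $1=1\cdot1+0$ would yield $1=0$. So RSP\* is not a law of the algebra of behaviors.

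The same objection applies to Salomaa's system, and for languages it received two answers. Kozen [6] gave a finite axiomatization by quasi-identities, that is, by equations and implications between equations. Krob [7] proved the completeness of infinite equational systems proposed by Conway [8], one of which uses only boundedly many variables. This leads to two questions about bisimilarity:

**(Q)** Is it axiomatized by finitely many quasi-identities over $0,1,+,\cdot,{}^*$?

**(B)** Is it axiomatized by equations in a bounded number of variables?

**Earlier work.** Finite equational bases are known for binary iteration without 0 and 1 [9], and for a class without 0 and with restricted use of 1 [10]. Sewell [11] showed that no finite equational basis exists when 0 is present. Cohen [12] listed Horn axiomatization modulo bisimilarity as an open problem; the result of [5] answers it if side conditions are admitted. Algebraic axiomatizations are known for the more expressive calculus with general recursion [13]. We are not aware of an earlier answer to **(Q)** or **(B)**.

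**Two obstacles.** Kozen's method solves arbitrary finite systems of linear equations. It is unavailable here, because such systems need not have solutions among star behaviors [1]. Nor can one take derivations in Mil and express the proviso by equational premises, because whatever is derivable about a letter is also derivable about 1.

**Our contribution.** We answer both questions.

**(Q)⁺** The finite system Alg of quasi-identities in Def. 3.1 is sound and complete for bisimilarity of all star expressions. (See Thm. 6.5.)

**(B)⁻** For every $k$ there is a valid identity without 0 that does not follow from the valid identities in at most $k$ variables. (See Thm. 7.2.)

Every equation provable in Alg is provable in Mil. So **(Q)⁺** strengthens the theorem of [5], which we do not use. Statement **(B)⁻** strengthens the non-existence of a finite equational basis, and shows that 1 causes this phenomenon even without 0.

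**Ideas from elsewhere.** We label occurrences of letters and work with follow sets, as in the position construction for automata [14]. Our cuts, and our analysis of the exits of a strongly connected component, are modeled on the cuts and the orbit property of Brüggemann-Klein and Wood [15]. Loops without exit were treated separately by Fokkink [16], and law (3.6) is Troeger's axiom [17]. The two overlapping subsystems in Lem. 6.3 play the role of the twin-crystals of [4], [5].

**Overview.** Sect. 2 recalls the process semantics, and Sect. 3 introduces Alg. In Sect. 4 we recover RSP\* for processes that can never terminate. Sect. 5 reduces completeness to a property of 'local systems', which Sect. 6 establishes by induction. Sect. 7 proves **(B)⁻**. Two verifications are in the appendix.

## 2. Star expressions and Milner's system

**Definition 2.1.** Fix a countably infinite set $A$ of *letters*, which serve both as actions and as variables. *Star expressions* are given by
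$$e,f::=0\mid 1\mid a\mid e+f\mid ef\mid e^*\qquad(a\in A).$$
We write $e^\omega$ for $e^*0$. The expressions $1$ and $e^*$ *terminate* ($\downarrow$); a sum terminates if a summand does, and a product if both factors do. Transitions are generated by:

$$\frac{}{a\xrightarrow{a}1}\qquad\frac{e_i\xrightarrow{a}e'}{e_1+e_2\xrightarrow{a}e'}\qquad\frac{e\xrightarrow{a}e'}{ef\xrightarrow{a}e'f}\qquad\frac{e{\downarrow}\quad f\xrightarrow{a}f'}{ef\xrightarrow{a}f'}\qquad\frac{e\xrightarrow{a}e'}{e^*\xrightarrow{a}e'e^*}$$

The *chart* of $e$ consists of the expressions reachable from $e$. It is finite [18]. *Bisimilarity* $\sim$ is the largest relation under which related expressions agree on termination and match each other's transitions with related targets. It is a congruence.

We call $e$ *guarded* if it does not terminate. The *norm* of $e$ is the length of a shortest path to a terminating vertex. If there is no such path, then the norm is $\infty$, and $e$ is *unnormed*. By $\mathrm{in}(e)$ we denote the set of labels of transitions from $e$, and by $\mathrm{al}(e)$ the set of all labels in its chart. We put $o(e)=1$ if $e{\downarrow}$, and $o(e)=0$ otherwise. The *guarded part* of $e$ is $e^\circ=\sum_{e\xrightarrow{a}e'}ae'$.

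**Definition 2.2.** Mil⁻ consists of the equations stating that $+$ is associative, commutative and idempotent with unit 0, that the product is associative with unit 1, and
$$(x+y)z=xz+yz,\qquad 0x=0,\qquad x^*=1+xx^*,\qquad(1+x)^*=x^*.$$
Mil is Mil⁻ together with RSP\*.

**Lemma 2.3.** *Mil⁻ proves $e=o(e)+e^\circ$ and $e^*=(e^\circ)^*$, as well as*
$$(e+f)^\circ=e^\circ+f^\circ,\qquad(ef)^\circ=e^\circ f+o(e)f^\circ,\qquad(e^*)^\circ=e^\circ e^*.$$
*If $e$ is unnormed, then it proves $ef=e$.*

*Proof.* The displayed equations restate the transition rules. The first two follow by induction on $e$, using $e^*=(o(e)+e^\circ)^*=(e^\circ)^*=1+e^\circ e^*$. The last follows by induction as well, since an unnormed expression is 0, a sum of unnormed expressions, or a product with an unnormed factor. □

## 3. The algebraic proof system

**Definition 3.1.** The system Alg consists of Mil⁻ and the following four axioms, in which all variables range over arbitrary expressions.

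**(P)** $\quad x(yx)^*0=(xy)^*0$.

**(S)** $\quad x^*(1+z)w=(x+y)^*(1+zw)$, where $w$ abbreviates $(yx^*(1+z))^*$.

**(R1)** $\quad uz=vz\ \Longrightarrow\ z=(r+u+xv)^*y$, where $z$ abbreviates $(r+u+xu)^*y$.

**(R2)** $\quad uz=vz\ \wedge\ (r+xv+u)^*=(r+xv+v)^*\ \Longrightarrow\ z=(r+xv)^*$, where $z$ abbreviates $(r+xu)^*$.

Derivations use instances of these axioms and the rules of equational logic.

Both implications replace $u$ by $v$ behind a prefix $x$ inside a loop. For guarded $x$ this is justified by RSP\*. If $x$ terminates, then the first steps of $u$ are first steps of the loop, and the replacement might lose them. Rule (R1) keeps them in a separate summand, and (R2) asks for a proof that they are redundant.

**Lemma 3.2.** *Provable equality in Alg is a bisimulation. Every equation provable in Alg is provable in Mil.*

The proof is a calculation with first steps, see Appendix A.1.

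**Convention 3.3.** Until the end of Sect. 6, '=' between expressions means provable equality in Alg, and $e\le f$ means $e+f=f$. Equality is preserved by substitution. By Lem. 2.3 and Lem. 3.2, two expressions are equal if and only if they agree on termination and have the same transitions up to equality of targets. In particular the norm, $\mathrm{in}$, $\mathrm{al}$, and $(\cdot)^\circ$ respect equality.

**Lemma 3.4.** *The following laws hold.*

$$(x+y)^*=x^*(yx^*)^*,\qquad(x^*y)^\omega=(x+y)^\omega\tag{3.1}$$
$$x^*(x+y)^*=(x+y)^*\tag{3.2}$$
$$z=r^*y,\ \ dz\le z\ \Longrightarrow\ z=(r+d)^*y\tag{3.3}$$
$$z=(r+x)^*y,\ \ vz=z\ \Longrightarrow\ z=(r+xv)^*y\tag{3.4}$$
$$1\le w,\ \ Q=(r+w+x)^*\ \Longrightarrow\ x^*wQ=Q=(r+x^*w)^*\tag{3.5}$$
$$(x+z)^*=x^*(1+z(x+z)^*)\tag{3.6}$$

*Proof.* The first part of (3.1) is (S) with $z=0$, and the second follows by (P). Taking $y=1$ gives $x^*=x^*x^{**}$. Hence $x^{**}=1+x^*=x^*$ and $x^*x^*=x^*$, so (3.1) implies (3.2).

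Law (3.3) is (R1) with $u=x=1$ and $v=1+d$. Law (3.4) is (R1) with $u=1$.

In (3.5) we have $Q\le wQ\le Q$, so $x^*wQ=Q$ by (3.2). Then (3.4) gives $Q=(r+w+xx^*w)^*=(r+x^*w)^*$. Finally, (3.6) is (S) with $y=1$, simplified by (3.5). □

## 4. Fixed points without termination

In this section we show that RSP\* is admissible for unnormed solutions.

**Definition 4.1.** For unnormed $z$ we write $g\sqsubseteq_z f$ if $gz=fz$, and for all $s$:
$$(sg)^\omega=z\ \Longrightarrow\ (sf)^\omega=z.$$
We call $g$ *replaceable* if there is a bound $n\ge1$ such that $g\sqsubseteq_zf$ holds for all unnormed $z$ and all $f$ of norm at least $n$ with $gz=fz$.

The relation $\sqsubseteq_z$ is a preorder, and $g\sqsubseteq_zf$ implies $tg\sqsubseteq_ztf$. It also implies $g+r\sqsubseteq_zf+r$. This is because (P) and (3.1) give
$$(s(g+r))^\omega=s(rs+gs)^\omega=s((rs)^*gs)^\omega=(s(rs)^*g)^\omega,$$
and likewise for $f$.

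**Lemma 4.2.** *Every expression is replaceable.*

*Proof.* By (3.4), 1 is replaceable. We show by induction on $e$ that if $g$ is replaceable, then so is $eg$.

We use the following *splitting*. Let $f$ be guarded and $fz=p_1+p_2$. Let $f_i$ be the sum of those summands $af'$ of $f^\circ$ for which $p_i$ has an $a$-transition to an expression equal to $f'z$. By Conv. 3.3, $f=f_1+f_2$ and $f_iz=p_i$. The norm of $f_i$ is at least that of $f$.

The cases of 1 and of products are immediate, and sums are handled by splitting. For $e=0$, a guarded $f$ with $fz=0$ equals 0. For $e=a$, a guarded $f$ with $fz=agz$ is a nonempty sum $\sum_iaf_i$ with $f_iz=gz$. If the norm of $f$ exceeds the bound for $g$, then $ag=\sum_iag\sqsubseteq_z\sum_iaf_i=f$.

Now consider $e^*g$. By the induction hypothesis $e=e1$ is replaceable. Let $n$ be a common bound for $e$ and $g$. Let $z$ be unnormed, put $K=e^*gz$, and let $f$ have norm at least $n$ with $fz=K$. Then $K$ is unnormed, and $K=eK+gz$. Split $f=f_1+f_2$ with $f_1z=eK$ and $f_2z=gz$.

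Suppose that $(se^*g)^\omega=z$. Then $z=sK$, and by (P) and (3.1),
$$K=(e^*gs)^\omega=(e+gs)^\omega.$$
As $f_1sK=eK$ and $f_1s$ has norm at least $n$, we have $e\sqsubseteq_Kf_1s$. Therefore $K=((f_1+g)s)^\omega$, and so $z=sK=(s(f_1+g))^\omega$. Since $g\sqsubseteq_zf_2$, we obtain $z=(sf)^\omega$. □

**Proposition 4.3.** *If $z$ is unnormed, $f$ is guarded, and $z=fz+g$, then $z=f^*g$.*

*Proof.* The summand $g$ of $z$ is unnormed. So $h=f+g$ is guarded, and $z=hz$. We have $zz=z=h^nz$, and $h^n$ has norm at least $n$. Hence $z\sqsubseteq_zh^n$ for some $n\ge1$. From $z^\omega=z$ we conclude $z=(h^n)^\omega$.

Since $h^{n-1}h^\omega=h^\omega$, law (3.4) gives $(h^n)^\omega=h^\omega$. Finally $h^\omega=f^*gh^\omega=f^*g$ by (3.6). □

## 5. Local systems and cuts

We now pass to expressions in which each letter determines what can happen after it.

**Definition 5.1.** A *local system* $\Gamma=\langle V,\mathrm{fol}\rangle$ consists of a set $V$ of letters and a *follow set* $\mathrm{fol}(a)\subseteq V\cup\{\checkmark\}$ for each $a\in V$. We view $\Gamma$ as a graph on $V$, with edges from $a$ to the letters in $\mathrm{fol}(a)$. Its *size* is the number of letters plus the number of edges. A letter $a$ is *final* if $\checkmark\in\mathrm{fol}(a)$. It is *live* if it has a possibly empty path to a final letter.

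For $q\subseteq V\cup\{\checkmark\}$ let $e[q]=\mathrm{in}(e)\cup q$ if $e{\downarrow}$, and $e[q]=\mathrm{in}(e)$ otherwise. We say that $e$ *fits* $q$ (in $\Gamma$) if for every transition $e_1\xrightarrow{a}e_2$ in the chart of $e$ we have $a\in V$ and $e_2[q]=\mathrm{fol}(a)$. We abbreviate the set $\{\checkmark\}$ to $\checkmark$.

**Lemma 5.2.** *Fitting is invariant under bisimilarity, and:*

1. *$e+f$ fits $q$ if and only if $e$ and $f$ do.*
2. *If $e$ fits $f[q]$ and $f$ fits $q$, then $ef$ fits $q$. The converse holds if $e$ is normed. Moreover $(ef)[q]=e[f[q]]$.*
3. *$e^*$ fits $q$ if and only if $e$ fits $\mathrm{in}(e)\cup q$.*
4. *For unnormed $e$, fitting $q$ does not depend on $q$.*
5. *If $e$ fits $q$, then so does $ae_2$ for every transition $e_1\xrightarrow{a}e_2$ in the chart of $e$.*

*Proof.* By inspection of the transition rules. □

**Definition 5.3.** $\Gamma$ is *rigid* if $e=f$ holds whenever $e$ and $f$ fit $\checkmark$ and $e[\checkmark]=f[\checkmark]$. A *presentation* $E$ of $\Gamma$ assigns to each $a\in V$ an expression $E(a)$ that fits $\checkmark$, with $E(a)[\checkmark]=\{a\}$; we set $E(\checkmark)=1$.

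Maps $N$ from $V\cup\{\checkmark\}$ to expressions are extended to finite sets by $N(q)=\sum_{a\in q}N(a)$. If $\Gamma$ is finite and rigid with presentation $E$, then Lem. 5.2 gives:
$$gE(q)=E(g[q])\quad\text{whenever $g$ fits $q$.}\tag{5.1}$$
In particular $E(a)=aE(\mathrm{fol}(a))$.

**Lemma 5.4.** *If all finite local systems are rigid, then $e\sim f$ implies $e=f$.*

*Proof.* Take a letter $\langle a,k\rangle$ for each letter $a$ and each expression $k$, where bisimilar $k$ give the same letter. These are countably many, so we may regard them as members of $A$. Let $\tau(k)$ consist of all $\langle a,k'\rangle$ with $k\xrightarrow{a}k'$, and of $\checkmark$ if $k{\downarrow}$. Put $\mathrm{fol}(\langle a,k\rangle)=\tau(k)$. Define labeled expressions by $0_k=0$, $1_k=1$, and
$$a_k=\langle a,k\rangle,\quad(e+f)_k=e_k+f_k,\quad(ef)_k=e_{fk}\,f_k,\quad(e^*)_k=(e_{e^*k})^*.$$
By induction on $e$, the expression $e_k$ terminates if and only if $e$ does, and $\mathrm{in}(e_k)=\{\langle a,e'k\rangle\mid e\xrightarrow{a}e'\}$. Thus $e_k[\tau(k)]=\tau(ek)$. Induction with Lem. 5.2 now shows that $e_k$ fits $\tau(k)$.

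Let $e\sim f$, and take $k=1$. Then $e_k$ and $f_k$ fit $\checkmark$, and $e_k[\checkmark]=f_k[\checkmark]$. The letters reachable from this set are those of $\mathrm{al}(e_k)$, so they form a finite local system. Its rigidity gives $e_k=f_k$. Substituting $a$ for each letter $\langle a,\cdot\rangle$ yields $e=f$. □

**Lemma 5.5.** *Let $\Gamma$ be finite, and let $\sigma$ substitute guarded expressions for letters. Let $N$ map $V\cup\{\checkmark\}$ to unnormed expressions such that $N(a)=\sigma(a)N(\mathrm{fol}(a))$ for all $a\in V$. If $e$ fits $q$, then*
$$\sigma(e^\circ)N(q)=N(\mathrm{in}(e)),\quad\text{and hence}\quad\sigma(e)N(q)=N(e[q]).$$

*Proof.* We use induction on $e$. Constants and letters are immediate. Sums and products follow from Lem. 2.3 and Lem. 5.2, where a product with an unnormed left factor equals that factor.

Let $e=f^*$ and $y=\mathrm{in}(f)\cup q$. By the induction hypothesis $\sigma(f^\circ)N(y)=N(\mathrm{in}(f))$, so $N(y)=\sigma(f^\circ)N(y)+N(q)$. Prop. 4.3 gives $\sigma(f^*)N(q)=N(y)$. Hence $\sigma(f^\circ f^*)N(q)=N(\mathrm{in}(f))$. □

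We need two ways of making a finite local system smaller. The first restricts it to a part with a single set of exits.

**Lemma 5.6.** *Let $\Gamma$ be finite with presentation $E$. Let $\Delta\subseteq V$ satisfy $\mathrm{fol}(a)\subseteq\Delta$ for all $a\in\Delta$. Let $g$ fit $q$, put $U=\mathrm{al}(g)\cup\Delta$ and $G=q\setminus U$, and assume $G\neq\varnothing$. Call $p$ admissible if $p\setminus U\in\{\varnothing,G\}$, and let $p^\flat$ result from such a $p$ by replacing $G$, if present, by $\checkmark$. Then:*

1. *$\mathrm{fol}(a)$ is admissible for $a\in U$. So the sets $\mathrm{fol}(a)^\flat$ define a local system $\Gamma|U$ on $U$.*
2. *If $h$ fits an admissible $p$ in $\Gamma$, and $\mathrm{al}(h)\subseteq U$, then $h$ fits $p^\flat$ in $\Gamma|U$.*
3. *$\Gamma|U$ has a presentation that agrees with $E$ on $\Delta$.*

*Proof.* For $a\in\mathrm{al}(g)$ we have $\mathrm{fol}(a)=g_a[q]$, where $g_a$ is the target of an $a$-transition in the chart of $g$. This gives (1). Statement (2) follows from $h'[p]^\flat=h'[p^\flat]$ for the vertices $h'$ of the chart of $h$.

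For (3), put $t_a=E(a)$ for $a\in\Delta$, which is unnormed, and $t_a=ag_a$ for the other $a\in U$. All $t_a$ fit $q^\flat$ in $\Gamma|U$. For $s=\sum_{a\in q\cap U}t_a$ we have $s^*[\checkmark]=q^\flat$. So $a\mapsto t_as^*$ is the required presentation. □

The second way removes edges. For a set $I$ of letters, the *cut* $\Gamma^I$ results from $\Gamma$ by deleting $I$ from the follow sets of all final letters. To imitate this on expressions we must delete summands at arbitrary depth. The next relation says when they can be put back.

**Definition 5.7.** We write $g\preceq_df$ if both of the following hold:

- **(a)** $gz=fz$ for all $z$ with $dz\le z$.
- **(b)** $(r+g)^*=(r+f)^*$ for all $r$ such that $Q=(r+g)^*$ satisfies $dQ\le Q$.

**Lemma 5.8.** *The relation $\preceq_d$ is a preorder that is compatible with $+$ and grows with $d$. If $1\le g$, then $g\preceq_dg+d$. If $g\preceq_df$, then $tg\preceq_dtf$ for all $t$.*

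*Proof.* The first statement is immediate. For the second, (a) follows from $dz\le z\le gz$, and (b) from (3.3). For the third, (a) is clear.

For (b), let $Q=(r+tg)^*$ satisfy $dQ\le Q$, and put $Q'=(r+g+tg)^*$. By (3.2), $QQ'=Q'$. Hence $dQ'=dQQ'\le Q'$, and so $gQ'=fQ'$. Now (R1) gives $Q'=(r+tf+g)^*$. Then condition (b) for $g\preceq_df$ gives $Q'=(r+tf+f)^*$. As also $gQ=fQ$, both premises of (R2) hold, and we obtain $Q=(r+tf)^*$. □

**Lemma 5.9.** *Let $e$ fit $q$ in $\Gamma$, where $\checkmark\in q$, and let $I$ be a set of letters. There are an expression $c$, called an $I$-cut of $e$, and a guarded expression $d$, its remainder, such that:*

1. *$c$ and $d$ fit $q\setminus I$ in $\Gamma^I$, and $\mathrm{al}(c)\cup\mathrm{al}(d)\subseteq\mathrm{al}(e)$, and $\mathrm{in}(d)\subseteq I$.*
2. *If $e$ is guarded, then so is $c$, and $\mathrm{in}(c)=\mathrm{in}(e)$. Otherwise $c{\downarrow}$, and $\mathrm{in}(c)=\mathrm{in}(e)\setminus I$.*
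3. *$cw\preceq_{dw}ew$ for all $w\ge1$.*

*Proof.* We use induction on $e$. In each case (1) and (2) follow from the construction by Lem. 5.2, so we verify (3). For $0$, $1$, and letters take $c=e$ and $d=0$. Below, $c_i,d_i$ are the expressions obtained for $e_i$.

*Case $e=e_1+e_2$.* If $e$ is guarded, take $c=c_1+c_2$ and $d=d_1+d_2$. Otherwise expand $c_1+c_2$ by Lem. 2.3 and write it as $c+t$, where $t$ collects the summands that begin with a letter of $I$. Take $d=d_1+d_2+t$. By Lem. 5.8, $cw\preceq_{dw}cw+tw\preceq_{dw}ew$.

*Case $e=e_1e_2$.* If $e_1$ is unnormed, then $e=e_1$, and the induction hypothesis applies. Otherwise $e_1$ fits $e_2[q]$ and $e_2$ fits $q$.

If $e_2$ is guarded, then $\mathrm{al}(e_1)$ has no final letters, so $e_1$ also fits $e_2[q]$ in $\Gamma^I$. Take $c=e_1c_2$ and $d=d_2$, and apply Lem. 5.8. If $e_2{\downarrow}$, take $c=c_1c_2$ and $d=d_1c_2+d_2$. Since $c_2w\ge1$,
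$$c_1c_2w\ \preceq_{dw}\ e_1c_2w\ \preceq_{dw}\ e_1e_2w.$$

*Case $e=f^*$.* The expression $1+f$ fits $\mathrm{in}(f)\cup q$. The induction hypothesis for $f$ and the construction for sums give a cut $c_0$ of $1+f$ with remainder $d_0$, so that $c_0\preceq_{d_0}1+f$. Take $c=c_0^*$ and $d=d_0c_0^*$.

For (a), assume $dwz\le z$ and put $Y=c_0^*wz$. Then $d_0Y\le z\le wz\le Y$. By (3.3), condition (b) with $r=d_0$, and (3.6), in this order,
$$Y=(d_0+c_0)^*wz=(d_0+f)^*wz=f^*(wz+d_0Y)=f^*wz.$$

For (b), let $Q=(r+c_0^*w)^*$ satisfy $dwQ\le Q$. By (3.5), $Q=(r+w+c_0)^*$ and $d_0Q=dwQ\le Q$. Hence $Q=(r+w+f)^*=(r+f^*w)^*$. □

## 6. Completeness

We prove rigidity by induction on size. In the next three lemmas we assume:

**(H)** $\Gamma$ is finite, it has a presentation $E$, and all smaller local systems are rigid.

Let $N$ be a map with $N(\checkmark)=1$, and let $g$ fit $q$. We say that $N$ *realizes* $\langle g,q\rangle$ if $gN(q)=N(g[q])$. If $N$ realizes all fitting pairs, then $\Gamma$ is rigid.

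By Lem. 5.2 and induction on $g$, it suffices to check this for letters and for stars. For a star $f^*$ we may assume that $f$ is guarded. If $f$ is unnormed, then $f^*=1+f$, and it suffices that $N$ realizes $\langle f,\varnothing\rangle$.

**Lemma 6.1.** *Assume (H). If $\Gamma$ has a final letter, and some letter $b$ belongs to the follow sets of all final letters, then $\Gamma$ is rigid.*

*Proof.* The system $\Gamma'=\Gamma^{\{b\}}$ is smaller, hence rigid. The $\{b\}$-cuts of the $E(a)$ form a presentation $E'$ of it. Put
$$L=E'(b)^*,\qquad N(a)=E'(a)L\quad(a\in V).$$
As $L=1+N(b)$, we have
$$N(p)=E'(p\setminus\{b\})L\qquad\text{if }\checkmark,b\in p.\tag{6.1}$$
Let $e$ fit $q$. We distinguish three cases.

*Case 1: $\checkmark\notin q$.* Then $\mathrm{al}(e)$ has no final letters, so $e$ fits $q$ in $\Gamma'$. Multiplying (5.1) on the right by $L$ shows that $N$ realizes $\langle e,q\rangle$.

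*Case 2: $\checkmark,b\in q$.* Let $c$ be a $\{b\}$-cut of $e$ with remainder $d$. By (5.1) and (6.1), $dN(q)\le N(b)\le N(q)$. So Lem. 5.9 gives
$$eN(q)=cN(q)=E'(c[q\setminus\{b\}])L=N(e[q]).$$

*Case 3: $\checkmark\in q$ and $b\notin q$.* No letter fits such a set. In view of Case 1 it remains to treat $e=f^*$ with $f$ guarded and normed. Put
$$y=\mathrm{in}(f)\cup q,\qquad F=\mathrm{al}(f),\qquad I=y\setminus\{\checkmark\},\qquad J=I\cup\{b\}.$$
We have to show $f^*N(q)=N(y)$. We first construct a loop for which this holds, and then compare it with $f$.

As $f$ fits $y$, every final letter in $F$ has $J$ in its follow set. There is such a letter, because $f$ is guarded and normed. Since $b\notin q$, it follows that $b\in F$. Since $I\ne\varnothing$, it follows that $\Gamma^I$ is smaller than $\Gamma$, hence rigid.

For $a\in F$ choose the target $f_a$ of an $a$-transition in the chart of $f$, and let $h_a$ be a $J$-cut of $af_a$. Then $h_a$ is guarded, $\mathrm{in}(h_a)=\{a\}$, $\mathrm{al}(h_a)\subseteq F$, and $h_a$ fits $\checkmark$ in $\Gamma^J$. Because all final letters in $F$ are followed by all of $J$, we find:

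- $h_a$ fits $y\setminus\{b\}$ in $\Gamma'$;
- if $b\notin y$, then $h_a$ fits $\{\checkmark,b\}$ in $\Gamma^I$.

Let $h=h_b$, let $k$ be the sum of the $h_a$ with $a\in(I\cap F)\setminus\{b\}$, and let $g=E'(q\setminus\{\checkmark\})$. Then $k^*$ fits $q$ in $\Gamma'$, and (5.1) gives
$$E'(y\setminus\{b\})=k^*(1+g),\qquad E'(a)=h_ak^*(1+g)\quad(a\in F).$$
In particular $L=(hk^*(1+g))^*$. For $Y=k^*(1+g)L$ we obtain, using (S) and $N(q)=1+gL$:
$$Y=(k+h)^*N(q),\qquad h_aY=N(a)\quad(a\in F).\tag{6.2}$$

For $a\in I\cap F$ put $s_a=h_a$ if $b\in y$, and $s_a=h_ah^*$ if $b\notin y$. In both cases $s_a$ fits $\checkmark$ in $\Gamma^I$. Let $s$ be the sum of the $s_a$. We claim:
$$s^*N(q)=N(y),\qquad s_aN(y)=N(a)\quad(a\in I\cap F).\tag{6.3}$$
If $b\in y$, then $s=k+h$ and $Y=N(y)$, so this is (6.2). If $b\notin y$, then $s=kh^*$, and $h^*s^*N(q)=Y$ by (3.1). Hence $s^*N(q)=N(q)+kY=N(y)$, and $s_aN(y)=h_aY=N(a)$.

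Now let $c$ be an $I$-cut of $f$ with remainder $d$, and let $t=\sum_{a\in q\cap F}s_a$. The expressions $t+c$, $s$, and $s+d$ are guarded, fit $\checkmark$ in $\Gamma^I$, and have the same set $I\cap F$ of initial letters. By rigidity of $\Gamma^I$ they are equal.

So $s^*=(t+c)^*$ and $ds^*\le s^*$. From $c\preceq_df$ we get $s^*=(t+f)^*$. By (6.3) and (3.6),
$$N(y)=(f+t)^*N(q)=f^*\bigl(N(q)+tN(y)\bigr)=f^*N(q),$$
where the last step uses $tN(y)=N(q\cap F)\le N(q)$. □

A *source component* of $\Gamma$ is a strongly connected component $C$ that is not entered by an edge from outside. Deleting it leaves a local system $\Gamma\setminus C$. Under (H), that system is rigid and is presented by $E$. We call $C$ *cyclic* if it contains a cycle.

**Lemma 6.2.** *Assume (H). If $\Gamma$ has a cyclic source component $C$ of live letters, then $\Gamma$ is rigid.*

*Proof.* Let $\Delta$ be the set of letters that are not live, and put $U=C\cup\Delta$. We first observe:
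$$\text{if $g$ fits a set that meets $C$, then }\mathrm{al}(g)\subseteq U.\tag{6.4}$$
Indeed, consider an $a$-transition to $g'$ in the chart of $g$. If $g'$ is normed, then $\Gamma$ has a path from $a$ to $C$, so $a\in C$. Otherwise no final letter is reachable from $a$, so $a\in\Delta$.

Choose a syntactically smallest expression $g$ such that $\mathrm{al}(g)$ meets $C$ and $g$ fits a set $q$ disjoint from $C$. One exists, since $E(a)$ qualifies for $a\in C$. It is not a letter, because $C$ is cyclic, and by minimality it is not a sum. Suppose that it is $g_1g_2$. By minimality $g_1$ is normed, and $\mathrm{al}(g_2)$ misses $C$. But then $g_1$ qualifies with the set $g_2[q]$, a contradiction. So $g$ is a star $u^*$.

Every successor in $C$ of a letter in $\mathrm{al}(u)$ is again in $\mathrm{al}(u)$. Hence $C\subseteq\mathrm{al}(u)$. As $C$ is a source component, $\mathrm{in}(u)$ contains some $b\in C$. By (6.4), $\mathrm{al}(u)\cup\Delta=U$. The set $G=q\setminus U$ is nonempty, because the letters of $C$ are live. So Lem. 5.6 applies.

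If $U=V$, then $G=\{\checkmark\}$. Every final letter then leads to a terminating vertex of the chart of $u$, and is therefore followed by $b$. In this case Lem. 6.1 applies.

Otherwise $\Gamma|U$ is smaller, hence rigid. Let $E_U$ be its presentation from Lem. 5.6. Put $N(a)=E_U(a)E(G)$ for $a\in U$, and $N(a)=E(a)$ for $a\notin C$. The two clauses agree on $\Delta$, where $E(a)$ is unnormed. By (5.1) for $\Gamma\setminus C$ and for $\Gamma|U$, respectively, $N$ realizes a fitting pair $\langle h,p\rangle$ in each of these situations:

- (i) $\mathrm{al}(h)$ and $p$ miss $C$;
- (ii) $\mathrm{al}(h)\subseteq U$, and $p$ is admissible.

These cover all letters. Let $f^*$ fit $p$, with $f$ guarded. If $\mathrm{in}(f)\cup p$ misses $C$, then (i) applies. Otherwise $\mathrm{al}(f)\subseteq U$ by (6.4). If $f$ is unnormed, then (ii) applies to $\langle f,\varnothing\rangle$. If $f$ is normed, then some $a\in U$ leads to a terminating vertex of its chart. So $p\setminus U=\mathrm{fol}(a)\setminus U$, and (ii) applies to $\langle f^*,p\rangle$. □

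**Lemma 6.3.** *Assume (H). If $\Gamma$ has no final letter, and has a cyclic source component $C$, then $\Gamma$ is rigid.*

*Proof.* It suffices to find unnormed expressions $N(a)$ with
$$N(a)=aN(\mathrm{fol}(a))\qquad(a\in V).\tag{6.5}$$
For if $e$ fits $\checkmark$, then $e^\circ$ is unnormed. Lem. 5.5, with the identity substitution and $N(\checkmark)=0$, then gives $e=o(e)+N(\mathrm{in}(e))$.

Put $\Delta=V\setminus C$. On $\Delta$ the presentation $E$ satisfies (6.5). If $C=\{a\}$, we extend it by $N(a)=\bigl(a(1+E(\mathrm{fol}(a)\cap\Delta))\bigr)^\omega$.

Let $|C|\ge2$. Choose a syntactically smallest $g$ that fits some set and satisfies $C\subseteq\mathrm{al}(g)$. One exists, since $E(a)$ qualifies for $a\in C$. By minimality $g$ is $g_1+g_2$, or $g_1g_2$ with $g_1$ normed. Each $g_i$ fits a set $q_i$. The sets $U_i=\mathrm{al}(g_i)\cup\Delta$ are proper subsets of $V$ whose union is $V$.

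Since $C$ is strongly connected, an edge leaves $U_i$. Therefore $G_i=q_i\setminus U_i$ is nonempty and part of a follow set, so that $G_1\subseteq U_2$ and $G_2\subseteq U_1$. By Lem. 5.6 and (H), the systems $\Gamma|U_i$ are rigid and have presentations $E_i$. Define the unnormed expressions
$$X_1=\bigl(E_2(G_1)E_1(G_2)\bigr)^\omega,\qquad X_2=E_1(G_2)X_1,\qquad N_i(a)=E_i(a)X_i\quad(a\in U_i).$$
Then $X_1=N_2(G_1)$ and $X_2=N_1(G_2)$. Let $X_i^a$ be $X_i$ if $G_i\subseteq\mathrm{fol}(a)$, and 0 otherwise. By (5.1),
$$N_i(a)=a\bigl(N_i(\mathrm{fol}(a)\cap U_i)+X_i^a\bigr)\qquad(a\in U_i).$$
So if $N_1$ and $N_2$ agree on $B=U_1\cap U_2$, their union satisfies (6.5).

For $a\in B$ the set $\mathrm{fol}(a)\setminus B$ is the union of those $G_j$ that it contains. Thus, for both $i=1,2$,
$$N_i(a)=a\bigl(N_i(\mathrm{fol}(a)\cap B)+X_1^a+X_2^a\bigr)\qquad(a\in B).\tag{6.6}$$
Let $\sigma$ replace every letter of $U_1\setminus B$ by $X_2$ and fix all others. Let $N_i'$ agree with $N_i$ on $B$, have value $X_2$ on $U_1\setminus B$, and have value $X_1$ at $\checkmark$. By (6.6), and as $X_2$ is unnormed, both $N_1'$ and $N_2'$ satisfy the hypothesis of Lem. 5.5 for $\Gamma|U_1$ and $\sigma$. Hence
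$$N_1(a)=\sigma(E_1(a))X_1=N_2(a)\qquad(a\in B).\qquad\square$$

**Proposition 6.4.** *Every finite local system is rigid.*

*Proof.* We use induction on size. Let $e$ and $f$ fit $\checkmark$ in $\Gamma$, with $e[\checkmark]=f[\checkmark]$. Both $\mathrm{al}(e)$ and $\mathrm{al}(f)$ consist of the letters reachable from $\mathrm{in}(e)$. If there are none, then $e=o(e)=f$. If they do not exhaust $V$, we restrict $\Gamma$ to them and use the induction hypothesis. Otherwise $\Gamma$ has a presentation by Lem. 5.2(5), so (H) holds.

Choose a source component $C$, consisting of live letters if there are any. This is possible because predecessors of live letters are live. If $C$ is cyclic, then Lem. 6.2 or Lem. 6.3 applies.

Otherwise $C$ is a single letter that occurs in no follow set. Whenever $e\xrightarrow{a}e'$ and $f\xrightarrow{a}f'$, the targets then fit $\checkmark$ in $\Gamma\setminus C$, with $e'[\checkmark]=\mathrm{fol}(a)=f'[\checkmark]$. So $e'=f'$, and Lem. 2.3 gives $e=f$. □

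We can now state our main result.

**Theorem 6.5.** *Two star expressions are bisimilar if and only if they are provably equal in Alg. Consequently, star expressions modulo bisimilarity satisfy all axioms of Alg, and they form the free algebra over $A$ in the quasivariety that Alg defines.*

*Proof.* Soundness follows from Lem. 3.2, and completeness from Lem. 5.4 and Prop. 6.4. The quotient by provable equality is the free algebra. □

The theorem also holds over every finite alphabet, since additional letters in a derivation can be replaced by 0. By the second statement of Lem. 3.2 we recover:

**Corollary 6.6** (Grabmayer [5]). *Mil is complete for bisimilarity.*

## 7. Equations need unboundedly many variables

By Thm. 6.5 bisimilarity is closed under substitution. So the valid identities are precisely the pairs of bisimilar expressions. For $n\ge1$ put
$$u_n(h)=a_0\Bigl(b_1+a_1\bigl(b_2+\cdots+a_{n-1}(b_n+a_nh)\cdots\bigr)\Bigr),$$
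and consider the identity
$$u_n\bigl(1+u_n(1)\bigr)^*=u_n(1)^*.\tag{I$_n$}$$
Let $L_0=\{a_0,\checkmark\}$ and $L_i=\{a_i,b_i\}$ for $1\le i\le n$. Define a local system $\Gamma_n$ by $\mathrm{fol}(a_{i-1})=L_i$ and $\mathrm{fol}(b_i)=\mathrm{fol}(a_n)=L_0$. Both sides $e$ of (I$_n$) fit $\checkmark$ with $e[\checkmark]=L_0$. So (I$_n$) is valid by Prop. 6.4.

We evaluate expressions in the algebra of the four maps $\{0,1\}\to\{0,1\}$. Here 0 denotes the constant map 0, 1 denotes the identity $\mathrm{id}$, and
$$(\varphi+\psi)(c)=\max(\varphi(c),\psi(c)),\quad(\varphi\psi)(c)=\varphi(\psi(c)),\quad\varphi^*(c)=\max(c,\varphi(0)).$$
Let $\neg$ be negation. For every valuation $\nu$ of the letters, induction on $g$ shows:

**(V1)** If $g$ is unnormed, then $\nu(g)$ is constant.

**(V2)** If $g$ has a path to termination whose labels all have value $\mathrm{id}$, then $\nu(g)(1)=1$.

Evaluation does not respect bisimilarity in general, but it does when negation is kept off cycles.

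**Lemma 7.1.** *Let $s\sim t$. If no letter with $\nu$-value $\neg$ labels a transition on a cycle of the chart of $s$, then $\nu(s)=\nu(t)$.*

The proof is in Appendix A.2.

**Theorem 7.2.** *For $n>k$, the identity (I$_n$) does not follow in equational logic from the valid identities with at most $k$ variables.*

*Proof.* Let $\mu$ send $a_n$ to $\neg$ and all other letters to $\mathrm{id}$. Then $\mu(u_n(1))$ is constantly 1, and $\mu(u_n(1+u_n(1)))=\mathrm{id}$. So $\mu$ distinguishes the two sides of (I$_n$).

A derivation of (I$_n$) would give a chain of replacements of a subexpression $\sigma(s)$ by $\sigma(t)$, where $s\sim t$ has at most $k$ variables. All expressions in the chain are bisimilar, so they fit $\checkmark$ in $\Gamma_n$. We show that each replacement preserves the $\mu$-value.

If it takes place in the right factor of a product whose left factor is unnormed, this follows from (V1). Otherwise $\sigma(s)$ fits some set $q$, by Lem. 5.2. Put $\nu(x)=\mu(\sigma(x))$. It suffices to prove $\nu(s)=\nu(t)$.

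In $s$ and $t$, replace by $x0$ every variable $x$ for which $\sigma(x)$ is unnormed. This preserves $s\sim t$, the $\nu$-values, and the fact that $\sigma(s)$ fits $q$. Now all variables on a cycle of the chart of $s$, or on a path to a cycle, have normed images. By Lem. 5.2, for each transition $s_0\xrightarrow{y}s_1$ there, $\sigma(y)$ fits $\sigma(s_1)[q]$.

As $n>k$, we can choose $m\in\{1,\dots,n\}$ such that:
$$\text{no variable $y$ of $s$ satisfies }\varnothing\ne\mathrm{in}(\sigma(y))\subseteq L_m.\tag{7.1}$$

Suppose that a variable $x$ with $\nu(x)=\neg$ lies on a cycle. By (V2), every path of $\sigma(x)$ to termination contains $a_n$. Walk to the cycle and traverse it twice. Replace each variable $y$ by a *block*, a path of $\sigma(y)$ to termination. This yields a path of $\sigma(s)$.

Select the first $a_n$ in the block of $x$ in the second traversal. Since an earlier $a_n$ exists, the follow sets force the selected one to end a consecutive sequence $a_0a_1\cdots a_n$. Let the $a_m$ of this sequence be taken at the vertex $g$, in the block for a transition $s_0\xrightarrow{y}s_1$ of the cycle. Put $p=\sigma(s_1)[q]$.

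This $a_m$ is not the first step of its block. Otherwise $\mathrm{in}(\sigma(y))\subseteq\mathrm{fol}(a_{m-1})=L_m$, contrary to (7.1). Hence $a_{m-1}$ belongs to the same block, and $g[p]=L_m$.

The vertex $g$ does not terminate. Otherwise $\mathrm{in}(\sigma(s_1))\subseteq p\subseteq L_m$. But $\mathrm{in}(\sigma(s_1))$ is a union of sets $\mathrm{in}(\sigma(y'))$, and it is nonempty because $s_1$ lies on the cycle. This again contradicts (7.1).

It follows that $g\xrightarrow{b_m}g'$ for some $g'$, with $g'[p]=L_0$. Thus $g'{\downarrow}$ and $\checkmark\in p$. As $\checkmark\notin L_i$ for $i\ge1$, the block cannot end before the selected $a_n$. So it is the block of $x$. Leaving it at $g$ by $b_m$ gives a path of $\sigma(x)$ to termination without $a_n$, a contradiction.

Hence Lem. 7.1 applies, and $\nu(s)=\nu(t)$. □

Since (I$_n$) does not contain 0, the theorem also excludes a bounded-variable equational basis for the star expressions over $1,+,\cdot,{}^*$.

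## 8. Conclusion, and outlook

The side condition in Milner's system can be eliminated at the price of two equations and two implications (Thm. 6.5). Equations alone do not suffice, even infinitely many, if their number of variables is bounded (Thm. 7.2).

The completeness proof never asks for an expression whose chart is a bisimulation collapse, and so it is not affected by the counterexample in [4]. The collapse only supplies the letters of a local system. Where two subsystems overlap, their solutions are proved to agree.

We have not determined whether (P), (S), (R1), and (R2) are independent. Nor do we know whether the set of all quasi-identities that hold for star behaviors has a finite basis.

## Appendix A. Remaining proofs

### A.1. Supplement for Section 3

*Proof of Lem. 3.2.* Write $\equiv$ for provable equality in Alg, and $[e]$ for the class of $e$. Define
$$D(e)=\{\checkmark\mid e{\downarrow}\}\cup\{\langle a,[e']\rangle\mid e\xrightarrow{a}e'\},\qquad e\triangleright z=\{\langle a,[e'z]\rangle\mid e\xrightarrow{a}e'\}.$$
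The set $e\triangleright z$ depends only on $D(e)$ and $[z]$. Both operations send sums in $e$ to unions. Let $o(e)X$ be $X$ if $e{\downarrow}$, and $\varnothing$ otherwise. The transition rules give:

$$D(ez)=(e\triangleright z)\cup o(e)D(z),\qquad ef\triangleright z=(e\triangleright fz)\cup o(e)(f\triangleright z),$$
$$D(e^*y)=(e\triangleright e^*y)\cup D(y),\qquad e^*\triangleright z=e\triangleright e^*z.$$

We show by induction on derivations that $e\equiv f$ implies $D(e)=D(f)$, which says that $\equiv$ is a bisimulation. The congruence rules and the equations of Mil⁻ are immediate from these formulas.

Each remaining axiom has a conclusion of the form $Z=s^*t$, taking $t=1$ for (R2). Since $Z\equiv s^*t$, it suffices to check:
$$D(Z)=(s\triangleright Z)\cup D(t).\tag{A.1}$$

(P). Let $W=(yx)^\omega$ and $Z=xW$, so that $W\equiv yZ$. Then $D(W)=(y\triangleright Z)\cup o(y)(x\triangleright W)$. Hence
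$$D(Z)=(x\triangleright W)\cup o(x)(y\triangleright Z)=xy\triangleright Z.$$

(S). Let $Z=x^*(1+z)w$. Then
$$D(w)=\{\checkmark\}\cup(y\triangleright Z)\cup o(y)\bigl((x\triangleright Z)\cup(z\triangleright w)\bigr).$$
Therefore
$$D(Z)=(x\triangleright Z)\cup D(w)\cup D(zw)=((x+y)\triangleright Z)\cup D(1+zw).$$

(R1). We have $D(z)=(r\triangleright z)\cup(u\triangleright z)\cup(x\triangleright uz)\cup D(y)$. Since $uz\equiv vz$, the right-hand side of (A.1) is $D(z)\cup o(x)(v\triangleright z)$. By the induction hypothesis for the premise,
$$v\triangleright z\subseteq D(vz)=D(uz)\subseteq(u\triangleright z)\cup D(z)=D(z).$$

(R2). If $x$ is guarded, then $xu\triangleright z=x\triangleright uz=x\triangleright vz=xv\triangleright z$, which gives (A.1). If $x{\downarrow}$, then Mil⁻ proves $xu=u+xu$ and $xv=v+xv$. In the chain
$$z\equiv(r+u+xu)^*\equiv(r+u+xv)^*\equiv(r+xv+v)^*\equiv(r+xv)^*$$
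the links are justified by Mil⁻, (R1), the second premise, and Mil⁻. Each of them preserves $D$.

For the second statement of the lemma, read $D(e)$ as $e$, $e\triangleright z$ as $e^\circ z$, $\{\checkmark\}$ as 1, $\cup$ as $+$, and $\subseteq$ as $\le$. By Lem. 2.3 the four formulas at the start are then provable in Mil⁻. So the calculations of (A.1) derive $Z=s^\circ Z+t$ in Mil⁻ from the respective premises. Now RSP\* gives $Z=(s^\circ)^*t=s^*t$. The case of (R2) with $x{\downarrow}$ reduces to (R1) as above. □

### A.2. Supplement for Section 7

*Proof of Lem. 7.1.* Let the *rank* of an expression be the supremum, over the paths of its chart, of the number of labels with value $\neg$. Rank is invariant under bisimilarity. As charts are finite, the hypothesis says that $s$ has finite rank.

We claim that, for $g$ of finite rank, $\nu(g)(c)=1$ holds if and only if some path whose labels all have value $\mathrm{id}$ leads from $g$ to a vertex $g_1$ with one of these properties:

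- (i) $g_1{\downarrow}$, and $c=1$;
- (ii) $g_1\xrightarrow{x}g_2$, where $\nu(x)$ is constantly 1;
- (iii) $g_1\xrightarrow{x}g_2$, where $\nu(x)=\neg$ and $\nu(g_2)(c)=0$.

We use induction on $g$. Constants, letters and sums are immediate.

For a product $ef$, apply the induction hypothesis to $e$ with argument $\nu(f)(c)$. Alternatives (ii) and (iii) for $e$ are the corresponding alternatives for $ef$ with a transition inside $e$. Alternative (i) can occur only if $e$ is normed. Then $f$ has finite rank, and the induction hypothesis for $f$ accounts for the paths that continue into $f$.

For a star $e^*$ the claim is clear if $c=1$. Let $c=0$, so that $\nu(e^*)(c)=\nu(e)(0)$. As $e^*$ has finite rank, every transition with value $\neg$ in the chart of $e$ has an unnormed target $e_2$. By (V1), $\nu(e_2e^*)=\nu(e_2)$ for these targets. So $e^*$ has a path as in (ii) or (iii) if and only if $e$ has one, as is seen by keeping only the last pass through $e$. This proves the claim.

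In (iii) the expression $g_2$ has smaller rank than $g$. By induction on rank, the claim therefore implies that bisimilar expressions of finite rank have the same value. □
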